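\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}

\title{Double-critical graphs of connectivity six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Lov\'asz conjectured in 1966 that every double-critical
graph is complete. This is true for chromatic number $k\le5$. For $k=6$
and $k=7$, Kawarabayashi, Pedersen and Toft proved that a counterexample
would be $6$-connected and contractible to $K_k$. We construct, for every
$k\ge6$, infinitely many double-critical $k$-chromatic graphs of
connectivity exactly $6$. Hence the conjecture holds if and only if
$k\le5$, and the connectivity bound is best possible for every $k\ge6$.
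\end{abstract}

\section{Introduction}

A connected graph is \emph{double-critical} if deleting the two ends of
any edge lowers its chromatic number by two. The \emph{Double-Critical
Graph Conjecture} of Erd\H{o}s and Lov\'asz~\cite{Erdos} asserts that such
a graph must be complete. It is easy for chromatic number $k\le4$, and the
case $k=5$ is a theorem of Mozhan~\cite{Mozhan} and
Stiebitz~\cite{Stiebitz}. The conjecture is the case $a=2$ of the
Erd\H{o}s--Lov\'asz Tihany Conjecture: if $a,b\ge2$ and
$\chi(G)=a+b-1>\omega(G)$, then $G$ has disjoint subgraphs of chromatic
numbers at least $a$ and $b$. The latter is known in several classes of
graphs, among them quasi-line graphs~\cite{BKPS} and even-hole-free
graphs~\cite{Song}.

Kawarabayashi, Pedersen and Toft~\cite{KPT} studied the structure of a
counterexample. They proved that a non-complete double-critical
$k$-chromatic graph is $6$-connected, has minimum degree at least $k+1$
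and, for $k\in\{6,7\}$, has a $K_k$ minor. The last conclusion was
extended to $k=8$ by Albar and Gon\c{c}alves~\cite{AG} and to $k=9$ by
Rolek and Song~\cite{RS}. Rolek and Song also restricted the possible
separating sets of size six, and remarked that $7$-connectedness seems
hard to reach by the same method.

We show that the graphs described by these theorems exist, already for
$k=6$ and $k=7$, and we determine their least connectivity.

\begin{theorem}\label{th:main}
For every $k\ge6$ there are infinitely many non-complete double-critical
$k$-chromatic graphs of connectivity exactly $6$.
\end{theorem}

\begin{corollary}
The Double-Critical Graph Conjecture holds for chromatic number $k$ if and
only if $k\le5$. Equivalently, the Erd\H{o}s--Lov\'asz Tihany Conjecture
holds for the pair $(2,b)$ if and only if $b\le4$.
\end{corollary}

Thus, in the theorem of~\cite{KPT}, ``has a $K_k$ minor'' cannot be
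replaced by ``contains $K_k$'', nor ``$6$-connected'' by
``$7$-connected''. We do not address $K_k$ minors for $k\ge10$. Our graphs
are very large, and we have not tried to make them small.

The work lies in the case $k=6$. We build a graph together with a set of
\emph{states}. Apart from some states kept for creating the separating
set, each state names an edge and provides a $4$-colouring of the graph
without the ends of that edge. Every edge is named. A subgraph called the
frame forces any $5$-colouring to single out a state, and then the ends of
the named edge cannot be coloured. The difficulty is that the edges used
to enforce this must themselves be named. Each frame edge is dealt with by
a copy of a fixed graph, the port. The construction closes up because
$q^d$ ports can be controlled by $O(q^{d-1})$ frame edges.

The frame is a union of categorical powers of $K_4$. Encoding a state in
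this way is the long-code method from the theory of hardness of colouring,
and the lemma that makes it work here is due to Brakensiek and
Guruswami~\cite{BG}. Section~\ref{sec:powers} treats these powers and
Section~\ref{sec:port} the port. In Sections~\ref{sec:H}
and~\ref{sec:col} they are assembled into a graph $H$, and in
Section~\ref{sec:conn} Theorem~\ref{th:main} is obtained from two copies
of $H$.

\section{Notation}

Graphs are finite and simple, colourings are proper, and
$[n]=\{1,\dots,n\}$. For a finite non-empty set $J$, the graph $K_4^J$ has
the functions $J\to[4]$ as vertices, two being adjacent if they differ at
every coordinate. Its four constant functions form a clique. A \emph{list}
$L$ on $J$ assigns to each $j\in J$ a set $L(j)\subseteq[4]$ with
$|L(j)|\le2$. A function $f$ \emph{avoids} $L$ if $f(j)\notin L(j)$ for
all $j$.

\section{Five-colourings of powers of $K_4$}\label{sec:powers}

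The following is a case of a result in~\cite{BG}. We include a proof.

\begin{lemma}\label{lem:pivot}
Let $\psi$ be a $5$-colouring of $K_4^J$. There is a unique $j\in J$ for
which there exist a colour $T$ and a bijection
$\sigma:[4]\to[5]\setminus\{T\}$ with
\begin{equation}\label{eq:pivot}
\psi(f)\in\{\sigma(f(j)),T\}\quad\text{for all } f.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $|J|\ge2$. A \emph{$j$-line} consists of four functions
agreeing outside $j$. The $j$-lines correspond to the vertices of
$K_4^{J\setminus\{j\}}$, and we call them adjacent accordingly. A line is
\emph{rainbow} if it has four colours.

Four pairwise adjacent $j$-lines are the columns of a $4\times4$ grid in
which every colour class lies in a row or a column. If five rows and
columns cover the grid, they include all rows or all columns. In the first
case at least three columns are rainbow; in the second, every column has
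at most two colours. Grids sharing two columns are therefore in the same
case. Any $4$-clique of $K_4^{J\setminus\{j\}}$ can be turned into any
other by repeatedly exchanging the entries of two members in one
coordinate. So either every $j$-line has at most two colours, or no two
non-rainbow $j$-lines are adjacent. In the latter case call $j$
\emph{good}.

We show by induction that some coordinate is good. For $|J|=2$ this has
just been seen. Let $|J|\ge3$, suppose all lines have at most two colours,
and fix $j$. A colour repeated on a $j$-line is absent from all adjacent
$j$-lines. Choosing a repeated colour on each $j$-line thus gives a
$5$-colouring of $K_4^{J\setminus\{j\}}$. It has a good coordinate $j'$,
and hence two adjacent rainbow $j'$-lines. Each of them corresponds to
sixteen vertices of $K_4^J$, forming four $j$-lines with distinct chosen
colours. As each $j'$-line of $K_4^J$ has at most two colours, at most
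eight of the sixteen have the chosen colour of their $j$-line. So each of
these $j$-lines has two repeated colours. Two such $j$-lines are adjacent,
and a grid containing both needs six colours, a contradiction.

Let $j$ be good, and view each $j$-line as a map $[4]\to[5]$. Adjacent
lines $\lambda,\lambda'$ satisfy $\lambda(c)\ne\lambda'(c')$ for
$c\ne c'$, so adjacent rainbow lines differ in at most one place. Any two
lines have two adjacent common neighbours, hence a rainbow one. The graph
of injections $[4]\to[5]$, joined when they differ in one place, is the
Cayley graph of $S_5$ generated by the transpositions $(c\ 5)$. It is
bipartite and has no $4$-cycle. The injections occurring as lines induce a
subgraph of diameter at most two, that is, a star. Let $\sigma$ be its
centre and $T$ the colour missed by $\sigma$. If \eqref{eq:pivot} fails,
then $\lambda(c)=\sigma(c')$ for some line $\lambda$ and some $c\ne c'$.
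Every rainbow neighbour of $\lambda$ then equals the injection $\sigma'$
obtained from $\sigma$ by changing its value at $c'$ to $T$. Hence every
line has a neighbour equal to $\sigma'$, and \eqref{eq:pivot} holds for
$\sigma'$ and the colour it misses.

Finally, \eqref{eq:pivot} implies that some $j$-line is rainbow and that
no line in another direction is. So $j$ is unique.
\end{proof}

We call $j$ the \emph{pivot} and $T$ a \emph{spare colour}. If the colours
are named so that the constant function $c$ has colour $c$, then $T$
determines $\sigma$:
\begin{equation}\label{eq:sigma}
\sigma(c)=c\ \text{ if } c\ne T,\qquad \sigma(c)=5\ \text{ if } c=T.
\end{equation}

Suppose now that $\psi$ is a $5$-colouring of a graph containing $K_4^J$,
with colours named in this way and with pivot $j$. Let some further
vertices $v$ carry lists $L^v$, each such $v$ being adjacent to all
functions avoiding $L^v$. We say that $v$ \emph{spoils} the colour
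$c\in[4]$ if $\psi(v)=c\notin L^v(j)$.

\begin{lemma}\label{lem:spoil}
\begin{itemize}
\item[\textnormal{(a)}] At most one colour is spoiled.
\item[\textnormal{(b)}] If $v$ spoils $c$, if $\psi(u)=5$, and if
$|L^u(i)\cup L^v(i)|\le3$ for all $i\ne j$, then $c\in L^u(j)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v$ spoil $c$, and let $B$ be the set of functions $f$ avoiding $L^v$
with $f(j)=c$. If $T\notin\{c,5\}$, some $f\in B$ never takes the value
$T$. It has colour $c$ or $T$ and is adjacent both to $v$ and to the
constant $T$, which is impossible. So $T\in\{c,5\}$, and by
\eqref{eq:sigma} all of $B$ has colour $5$. Two such sets $B$ with
different values of $c$ are joined by an edge, which gives (a). In (b), if
$c\notin L^u(j)$, then $u$ has a neighbour in $B$.
\end{proof}

\section{The port}\label{sec:port}

We begin with a graph $O$, consisting of two adjacent \emph{ends} $x,y$
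and forty \emph{witnesses}. Each witness has a \emph{profile} $(c;a,b)$,
where $c$ is called its \emph{own colour}. We write $(c)$ for $(c;c,c)$.
The witnesses and edges are as follows.
\begin{itemize}
\item[(i)] There are four common neighbours of $x$ and $y$, with profiles
$(1;3,4)$, $(2;3,4)$, $(3)$ and $(4)$.
\item[(ii)] There is a leaf at $x$ with profile $(1;a,b)$ for all distinct
$a,b\in\{2,3,4\}$, and a leaf at $y$ with profile $(2;a,b)$ for all
distinct $a,b\in\{1,3,4\}$.
\item[(iii)] For each ordered pair of distinct $c,c'\in[4]$ there is a
path $xpp'y$, where the profiles of $p$ and $p'$ are
\[
\begin{array}{lll}
(1;2,3),&(2;3,1)&\text{if }(c,c')=(1,2),\\
(1;2,7-c'),&(c')&\text{if }c=1,\ c'\in\{3,4\},\\
(c),&(2;1,7-c)&\text{if }c\in\{3,4\},\ c'=2,\\
(c),&(c')&\text{otherwise.}
\end{array}
\]
\end{itemize}
For $S\subseteq[4]$, let $\rho_S$ give a witness with profile $(c;a,b)$
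the colour $c$ if $S=\emptyset$, the colour $a$ if $S=\{1\}$, and the
colour $b$ if $S=\{2\}$. For every other $S$ it gets $a$ if $3\in\{a,b\}$,
and $b$ if not. For $S\ne\emptyset$ put $\rho_S(x)=1$ and $\rho_S(y)=2$.
Then $\rho_\emptyset$ is a colouring of $O-x-y$, and every other $\rho_S$
is a colouring of $O$.

Note that $O-x$ is a tree of diameter four. The next lemma will let every
neighbour of $x$ play the part of $y$.

\begin{lemma}\label{lem:F}
There is a bipartite graph $F$ of girth at least $20$, with a set of
\emph{marked} vertices, one of which is the \emph{root}, such that
\begin{itemize}
\item[\textnormal{(a)}] $F$ is a union of copies of $O-x$, any two sharing
at most one vertex;
\item[\textnormal{(b)}] the marked vertices of each copy are those
corresponding to $N_O(x)$;
\item[\textnormal{(c)}] every marked vertex corresponds to $y$ in exactly
one copy, and the root lies in only one copy.
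\end{itemize}
\end{lemma}

\begin{proof}
Let $X=N_O(x)$. Take an $|X|$-regular bipartite graph of girth at least
$40$, with its edges properly coloured by $X$. For each vertex of the
first side take a copy of $O-x$. For each vertex $w$ of the second side,
identify into one marked vertex the vertices $r\in X$, where $r$ is taken
in the copy joined to $w$ by the edge of colour $r$. Let $F_0$ be the
bipartite double cover of the result. Each copy of the tree $O-x$ lifts to
two disjoint copies, so $F_0$ has all the required properties except for
having a root. Take one more copy of $O-x$, with $y$ as root, and identify
each of its other marked vertices with a marked vertex of a new copy
of~$F_0$.
\end{proof}

The \emph{port} $P$ is obtained from a \emph{central} copy of $O$, whose
ends $x,y$ are called the \emph{poles}. For every pole $w$ and every
witness $r$ adjacent to $w$, add a copy of $F$ with root $r$, and join $w$
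to all its marked vertices. The vertices other than the poles are
\emph{inner}. The \emph{gadgets} of $P$ are the central $O$ and the copies
of $O-x$, each completed by its pole to a copy of $O$. Every edge lies in
a gadget, and two gadgets share at most one inner vertex. Every edge $e$
at a pole joins the ends of a unique gadget $O_e$.

Give each inner vertex $v$ a \emph{class} $\cl(v)\in[3]$. In the central
gadget, the vertices $p$ in (iii) have class $2$ and all other witnesses
have class $3$. The two sides of a copy of $F$ get the classes $2,3$ if
its pole is $x$, and $1,3$ if its pole is $y$, in agreement with the root.
Then $x$ has no neighbour of class $1$, $y$ has none of class $2$, and
every edge between inner vertices has exactly one end of class $3$. In
particular the classes, with $1$ on $x$ and $2$ on $y$, form a colouring
of $P$, the \emph{class colouring}.

Call $(c,c')\in[4]^2$ \emph{harmless} if $3\notin\{c,c'\}$ or
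$(c,c')\in\{(1,3),(3,2)\}$.

\begin{lemma}\label{lem:idle}
A harmless pair of colours on $(x,y)$ extends to a colouring of $P$ minus
the edge $xy$ in which each inner vertex $v$ has colour $\cl(v)$ or $4$.
\end{lemma}

\begin{proof}
If no pole has colour $3$, give class $3$ the colour $3$. The other inner
vertices are independent, and each is adjacent to at most one pole. If a
pole has colour $3$, give the classes $1,2,3$ the colours $1,2,4$.
\end{proof}

For every edge $e$ of $P$ and $S\subseteq[4]$ we now define a
$4$-colouring $\varphi_{e,S}$. For $S\ne\emptyset$ it colours $P$, and for
$S=\emptyset$ it colours $P$ without the ends of $e$. The poles $x$ and
$y$, when present, have the colours $1$ and $2$.

\medskip\noindent\emph{Case 1: $e=uv$ with $u,v$ inner.}
Say $\cl(u)=3$ and $\cl(v)=\gamma$. Start from the class colouring. For
$S=\{1\},\{2\},\{3\},\{4\}$ give $(u,v)$ the colours
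\begin{equation}\label{eq:kinds}
(3,\gamma),\qquad(4,\gamma),\qquad(3,4),\qquad(4,3),
\end{equation}
respectively. In the last case also give colour $4$ to all inner
neighbours of $v$. For other sets $S$ no colour is changed.

\medskip\noindent\emph{Case 2: $e$ is incident with a pole.}
Use $\rho_S$ on $O_e$. We extend it to every copy of $F$ if $O_e$ is
central, and otherwise to the copy containing the witnesses of $O_e$.
Consider such a copy, with sides $F',F''$ and pole $w$. Let
$c_w\in\{1,2\}$ be the colour of $w$ in $\rho_{\{1\}}$, and let
$c_1,c_2,c_3$ be the other colours. The copy meets $O_e$ in a tree $Y$ of
diameter at most four, so its vertices within distance three of $Y$ induce
a tree. Colour the vertices outside $Y$ from $\{c_1,c_2,c_3\}$,
independently of $S$ and in order of their distance from $Y$:
\begin{itemize}
\item at distance one, use a colour which the neighbour in $Y$ has in no
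$\rho_S$ with $S\ne\emptyset$;
\item on $F'$, use any available colour at distance two, and $c_1$ beyond;
\item on $F''$, from distance two on, use $c_2$ or $c_3$ as available.
\end{itemize}
For $S=\emptyset$ the pole $w$ is absent, and we recolour with $c_w$ every
vertex at distance one which has the same colour as its neighbour in $Y$.

If $O_e$ is central, this finishes the definition. Otherwise the root of
the copy has the same colour for all $S\ne\emptyset$. Permute the colours,
in the same way for all $S$, so that $w$ has its prescribed colour and,
for $S\ne\emptyset$, the root has colour $3$ if its class is $3$ and
colour $4$ if not. Colour the remaining inner vertices $3$ or $4$ by the
same rule, and give the other pole its prescribed colour.

\medskip
For $i\in[4]$ let
\[
J_i=\{\ast\}\cup\{(e,S): e\in E(P),\ S\subseteq[4]\setminus\{i\}\}.
\]
Each inner vertex $v$ gets a list $L_i^v$ on $J_i$, given by
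\[
L_i^v(\ast)=\{\cl(v),4\},\qquad
L_i^v(e,S)=\{\varphi_{e,S}(v),\varphi_{e,S\cup\{i\}}(v)\},
\]
where an undefined value is omitted.

\begin{lemma}\label{lem:lists}
The inequality $|L_i^u(j)\cup L_i^v(j)|\le3$ holds
\begin{itemize}
\item[\textnormal{(a)}] for all $i$ and $j$, if $u,v$ are adjacent inner
vertices;
\item[\textnormal{(b)}] for $i\in\{1,2\}$ and $j\ne(e,\emptyset)$, if
$u,v$ are witnesses of $O_e$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose the two sets are disjoint and of size two. Clearly $j\ne\ast$; say
$j=(e',S)$. In Case 1 the sets of size two lie in $\{\gamma,3,4\}$, so
$e'$ is as in Case 2. We use the names of the colours before the
permutation. A vertex which is not a witness of $O_{e'}$ has a set of size
two only if $S=\emptyset$ and it was recoloured, and then the set is
$\{1,2\}$. For $S=\emptyset$ every set of size two meets $\{1,2\}$. Hence
$u$ and $v$ are witnesses of $O_{e'}$ with non-constant profiles.

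If they are adjacent, their profiles are $(1;2,3)$ and $(2;3,1)$, and
neither set contains $4$. This proves (a). In (b) we must have $e'=e$, so
$S\ne\emptyset$. By the definition of $\rho$, all sets of size two then
contain $3$ if $i=1$, and contain $4$ if $i=2$.
\end{proof}

\begin{proposition}\label{prop:port}
Let a graph contain $P$ and copies of $K_4^{J_1},\dots,K_4^{J_4}$ in which
the constant function $c$ is the same vertex, for each $c\in[4]$. Let each
inner vertex $v$ be adjacent to all functions avoiding $L_i^v$, for all
$i$. Then, for $e\in E(P)$, no $5$-colouring has pivot $(e,\emptyset)$ in
all four powers.
\end{proposition}

\begin{proof}
Suppose $\psi$ does, and name the colours so that the constant $c$ has
colour $c$.

First let $e=uv$ be as in Case 1. In the $i$th power, the lists of $u$ and
$v$ at the pivot are the singletons given by the $i$th pair in
\eqref{eq:kinds}. Suppose $\psi(u),\psi(v)\in[4]$. Some pair differs from
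$(\psi(u),\psi(v))$ in both places: the third if $\psi(u)=4$, and the
second or fourth otherwise. In that power two colours are spoiled,
contrary to Lemma~\ref{lem:spoil}(a). So $\{\psi(u),\psi(v)\}=\{c,5\}$.
Some pair does not contain $c$, and this contradicts
Lemmas~\ref{lem:spoil}(b) and~\ref{lem:lists}(a).

Now let $e$ be as in Case 2. After renaming, $O_e$ has ends $x,y$ and is
coloured by $\rho_S$. We consider only its witnesses and the first two
powers. A witness with profile $(c;a,b)$ has the sets $\{c,a\}$ and
$\{c,b\}$ at the two pivots, and their intersection is $\{c\}$. Thus a
witness whose colour is neither $c$ nor $5$ spoils that colour in at least
one of the two powers. By Lemmas~\ref{lem:spoil}(b)
and~\ref{lem:lists}(b), if $g$ is spoiled in a power, then every witness
of colour $5$ has $g$ in its set at that pivot.

Suppose some colour $g$ is spoiled in only one of the two powers. The
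argument is symmetric, so let it be the first. Then no colour is spoiled
in both, and every witness with profile $(c)$, $c\ne g$, has colour $c$.
If $g\ne1$, consider a leaf at $x$ with profile $(1;a,b)$, where
$\{a,b\}=[4]\setminus\{1,g\}$ and $a$ is not spoiled in the second power.
It cannot have any of the colours $5,a,b,g$, so it has colour $1$. Hence
$x$ has neighbours of all colours in $[4]\setminus\{g\}$. So has $y$, and
$\{\psi(x),\psi(y)\}=\{g,5\}$. A colour $g'$ spoiled in the second power
would likewise give $\{\psi(x),\psi(y)\}=\{g',5\}$, so there is none. But
then the common neighbour of $x$ and $y$ with own colour $g$ has colour
$g$ or $5$, a contradiction.

If no colour is spoiled, every witness has its own colour or the colour
$5$. If $g$ is spoiled in both powers, the same is true after
interchanging the colours $g$ and $5$, because only witnesses with own
colour $g$ could have colour $5$. Now if $\{\psi(x),\psi(y)\}=\{c,5\}$,
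the common neighbour with own colour $c$ has no colour available. If
$\psi(x)=c$ and $\psi(y)=c'$ lie in $[4]$, both witnesses on the path for
$(c,c')$ have colour $5$. Either way we have a contradiction.
\end{proof}

\section{The graph $H$}\label{sec:H}

\subsection*{States}

Let $Z$ be a $5$-regular bipartite graph without $4$-cycles, such as the
incidence graph of the projective plane of order four, and fix
$z_0\in V(Z)$. It will take care of the edges joining the ports to the
frame. For each $p\in V(Z)$ fix four distinct neighbours $p_1,\dots,p_4$,
all different from $z_0$, such that $p_1$ is not adjacent to $z_0$ unless
$p=z_0$. Put $D=[4]\times E(Z)$ and $d=|D|$. The elements of $D$ are
\emph{digits}, and $D_i=\{i\}\times E(Z)$.

An \emph{attachment} is a triple $A=(v,i,f)$, where $v$ is an inner vertex
of $P$, $i\in[4]$, and $f$ avoids $L_i^v$. For each attachment fix a
neighbour $\bar f$ of $f$ which also avoids $L_i^v$. Put $f_z=f$ for $z$
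on the same side of $Z$ as $z_0$, and $f_z=\bar f$ otherwise. A
\emph{mode} is an edge of $P$, or a pair $(A,p)$ with $A$ an attachment
and $p\in V(Z)$. Everything defined so far is of fixed size.

Let $q,N\ge2$ be integers, to be chosen later. Let $M$ be the set of pairs
$m=(\mu,\alpha)$, where $\mu$ is a mode and $\alpha\in[q]^D$. The
\emph{states} are the elements
\[
\omega=(m,s)=(\mu,\alpha,s)\quad\text{of}\quad
\Omega=M\times\{0,1,\dots,N\}.
\]
For $\alpha,\beta\in[q]^D$, let $\Delta(\alpha,\beta)$ be the set of
digits in which they differ, and put
$S(\alpha,\beta)=\{i:\Delta(\alpha,\beta)\cap D_i\ne\emptyset\}$.

The numbers $t\in[N]$ are \emph{slots}. A \emph{twist} is a pair of maps
$M\to S_4$. Each slot $t$ will be given a twist $(\tau_t,\tau'_t)$, and we
let $\pi_{t,\omega}$ be the permutation $\tau_t(m)$ if $s=t$, and
$\tau'_t(m)$ if $s\ne t$.

\subsection*{The frame}

For a map $\kappa$ defined on $\Omega$, let $K[\kappa]$ be the subgraph of
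$K_4^\Omega$ induced by the functions depending only on $\kappa(\omega)$.
It is a power of $K_4$ whose coordinates are the values of $\kappa$. If
$\kappa'$ is a function of $\kappa$, then $K[\kappa']\subseteq K[\kappa]$,
and by the uniqueness in Lemma~\ref{lem:pivot} the pivot of $K[\kappa']$
is the image of the pivot of $K[\kappa]$.

The \emph{frame} is the union of $K[m]$ and, for each slot $t$, of the
powers
\begin{gather*}
K[\sgn(s-t)],\\
C(t,\beta,\delta)=
K\bigl[\mu,\ \Delta(\alpha,\beta)\setminus\{\delta\},\
\tau_t(m),\ \tau'_t(m),\ \mathbf 1_{s=t}\bigr]
\end{gather*}
for $\beta\in[q]^D$ and $\delta\in D$, together with some extra edges
defined below. Note that $C(t,\beta,\delta)$ does not depend on the digit
$\delta$ of $\beta$.

Fix $t$ and $\beta$, and write $\Delta=\Delta(\alpha,\beta)$. For
$i\in[4]$ define a surjection $j_i:\Omega\to J_i$ by
\[
j_i(\omega)=
\begin{cases}
(\mu,\,S(\alpha,\beta)\setminus\{i\})&\text{if } s=t \text{ and }
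\mu\in E(P),\\
\ast&\text{otherwise.}
\end{cases}
\]
For $f\in K_4^{J_i}$ put $\hat f(\omega)=\pi_{t,\omega}(f(j_i(\omega)))$.
Then $f\mapsto\hat f$ embeds $K_4^{J_i}$ in $C(t,\beta,\delta)$ for every
$\delta\in D_i$, and the images of the constants do not depend on $i$.

Let $A=(v,i,f)$ be an attachment. Put $I(z_0)=D_i$, and for $z\ne z_0$ let
$I(z)$ consist of the digits $(i,\varepsilon)$ with $\varepsilon$ an edge
at $z$. For $z\in V(Z)$ define a function $z^A=z^A_{t,\beta}$ by
$z^A(\omega)=\pi_{t,\omega}(c)$, where $c=f_z(j_i(\omega))$, with the
following exceptions when $s=t$ and $\mu=(A,p)$ for some $p$:
\begin{equation}\label{eq:exc}
c=\begin{cases}
f_p(\ast)&\text{if } z=p_1,\ \Delta\subseteq I(p_1),\\
\cl(v)&\text{if } z=p_2,\ \Delta\subseteq I(p_2),\\
4&\text{if } z=p_3,\ \Delta\subseteq I(p_3),\\
4&\text{if } z\in N_Z(p_1)\setminus\{z_0\},\
\Delta\subseteq I(p_1)\cup I(z).
\end{cases}
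\end{equation}
Thus $z_0^A=\hat f$. The function $z^A$ lies in $C(t,\beta,\delta)$ for
all $\delta\in I(z)$, and it is unchanged when $\beta$ is altered within
$I(z)$.

Let $W=W(t,\beta,A,p)$ be the set of states with $s=t$, $\mu=(A,p)$ and
$\Delta\subseteq I(p)$. For $\delta\in I(p)$, membership of $W$ depends
only on the coordinate of $C(t,\beta,\delta)$. The \emph{extra edges} of
slot $t$ are the following, for all $\beta$ and $A$:
\begin{itemize}
\item $z^A$ is joined to $p^A$ whenever $zp\in E(Z)$;
\item for $p\in V(Z)$ and $\delta\in I(p)$, the vertex $p^A$ is joined to
every function in $C(t,\beta,\delta)$ which differs from it at all states
outside $W$.
\end{itemize}
This completes the frame. Let $E_t$ consist of the edges of the powers of
slot $t$ and its extra edges. The ends of an edge in $E_t$ lie in a common
power of slot $t$, depend only on $m$ and $\sgn(s-t)$, and differ whenever
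$s\ne t$. A slot has at most $dq^{d-1}+1$ powers, each with a bounded
number of coordinates. Hence
\begin{equation}\label{eq:count}
|E_t|\le C_0\,q^{d-1}
\end{equation}
for an absolute constant $C_0$. Fix $q\ge4C_0$.

\subsection*{Placing the ports}

A frame edge $xy$, with its ends ordered, \emph{fits} slot $t$ if the pair
\[
\bigl(\pi_{t,\omega}^{-1}(x(\omega)),\
\pi_{t,\omega}^{-1}(y(\omega))\bigr)
\]
equals $(1,2)$ for all states with $s=t$, and is harmless for all other
states.

\begin{lemma}\label{lem:fit}
For arbitrarily large $N$ one can choose the twists, and for each
$t\in[N]$ and $\beta\in[q]^D$ a frame edge $e_{t,\beta}$ fitting slot $t$,
so that every frame edge is some $e_{t,\beta}$.
\end{lemma}

\begin{proof}
Consider $xy\in E_t$ and one of the two sides $s<t$ and $s>t$. For each
$m$, the functions $x,y$ have constant, distinct values on this side; let
$\tau(m)$ map $1,2$ to them. As $\sgn(s-t)$ varies, $x$ and $y$ give at
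most six entries in all, so some colour occurs at most once among them.
Choose $\tau'(m)$ to map $3$ to this colour. If it does occur, let
$\tau'(m)$ also map $(3,2)$ or $(1,3)$ to the pair containing it. Then
$xy$ fits every slot on the chosen side which has the twist
$(\tau,\tau')$. We say that the edge \emph{requests} this twist for this
side. Similarly, an edge of $K[m]$ fits all slots with a suitable twist.

Written in terms of $m$ and $\sgn(s-t)$, the set $E_t$ depends only on the
twist $\theta$ of slot $t$; for $t=N$ one omits the sign $+1$. So we may
let the requests depend only on $\theta$. Let $a(\theta',\theta)$ count
the requests for $\theta'$, for both sides together. The set of twists is
finite and independent of $N$. By \eqref{eq:count}, the column sums of the
matrix $q^{-d}a$ are at most $1/2$. Hence
$n=\sum_{r\ge0}(q^{-d}a)^r\mathbf 1$ is a positive rational vector with
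$q^dn=an+q^d\mathbf 1$. Replacing $n$ by an arbitrarily large integral
multiple, we get
\[
q^d\,n(\theta')\ \ge\ \sum_\theta a(\theta',\theta)\,n(\theta)+|E(K[m])|
\qquad\text{for every }\theta'.
\]
Let $N=2\sum_\theta n(\theta)$, and in each half of $[N]$ give $n(\theta)$
slots the twist $\theta$. Each half then has enough positions $(t,\beta)$
for the edges of $K[m]$ and of all slots in the other half. At an unused
position $(t,\beta)$ take the edge joining the functions
$\omega\mapsto\pi_{t,\omega}(1)$ and $\omega\mapsto\pi_{t,\omega}(2)$,
which fits slot $t$.
\end{proof}

Fix such a choice. The graph $H$ is obtained from the frame as follows.
For each $(t,\beta)$ add a copy $P_{t,\beta}$ of $P$ whose poles are the
ends of $e_{t,\beta}$, in order, and whose inner vertices $v_{t,\beta}$
are new. For each attachment $A=(v,i,f)$ and each $z\in V(Z)$, join
$v_{t,\beta}$ to $z^A_{t,\beta}$. The graph $H$ is connected.

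The \emph{terminals} of $H$ are the sixteen vertices of
$K[\mathbf 1_{s=0}]\subseteq K[\sgn(s-1)]$. Let $\langle a,b\rangle$ be
the terminal with value $a$ for $s=0$ and $b$ for $s\ne0$. Since the ends
of an extra edge agree only within one slot, two terminals are adjacent
exactly when they differ in both entries.

\section{Colourings of $H$}\label{sec:col}

A state $(\mu,\alpha,t)$ with $t\ge1$ \emph{names} an edge of $H$. If
$\mu\in E(P)$, this is the copy of $\mu$ in $P_{t,\alpha}$. If $\mu=(A,p)$
with $A=(v,i,f)$, it is the edge joining $v_{t,\alpha}$ to
$p^A_{t,\alpha}$. By Lemma~\ref{lem:fit}, every edge of $H$ is named by
some state.

\begin{proposition}\label{prop:four}
\begin{itemize}
\item[\textnormal{(a)}] $H$ has a $4$-colouring in which each terminal
$\langle a,b\rangle$ has colour $a$.
\item[\textnormal{(b)}] For every edge $uw$ of $H$, the graph $H-u-w$ has
a $4$-colouring in which each remaining terminal $\langle a,b\rangle$ has
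colour $b$.
\end{itemize}
\end{proposition}

\begin{proof}
Take a state $\omega=(\mu,\alpha,s)$, and if $s\ne0$ delete the ends of
the edge it names. Give every remaining frame vertex $h$ the colour
$h(\omega)$. It suffices to show that this is proper and extends to the
ports.

Only an extra edge can be monochromatic, and only if it arises from some
$t,\beta,A$ with $s=t$ and $\mu=(A,p)$. Observe that
\begin{equation}\label{eq:del}
\text{if }\Delta\subseteq I(p),\text{ then }
p^A_{t,\beta}=p^A_{t,\alpha}\text{ has been deleted.}
\end{equation}
This settles the extra edges of the second kind. For an edge of $Z$,
\eqref{eq:exc} leaves two possible conflicts. One is between $p_1$ and
$z_0$, with $\Delta\subseteq I(p_1)$; then $p=z_0$ and
$\Delta\subseteq I(p)$. The other is between $p_3$ and a neighbour of
$p_1$, which must be $p$; then
$\Delta\subseteq I(p_3)\cap(I(p_1)\cup I(p))\subseteq I(p)$. In both cases
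\eqref{eq:del} applies.

Now consider a port $P_{t,\beta}$, and rename the colours by
$\pi_{t,\omega}^{-1}$.

If $t\ne s$, the vertices $z^A$ attached to an inner vertex $v$ have
colours outside $L_i^v(\ast)=\{\cl(v),4\}$. The values of the poles form a
harmless pair, and Lemma~\ref{lem:idle} applies.

If $t=s$, the poles have the values $1$ and $2$. For $\mu\in E(P)$ we use
$\varphi_{\mu,S}$ with $S=S(\alpha,\beta)$. This set is empty only for
$\beta=\alpha$, where the ends of $\mu$ have been deleted. A vertex $z^A$
with $A=(v,i,f)$ has a colour outside $L_i^v(\mu,S\setminus\{i\})$, and
this set contains $\varphi_{\mu,S}(v)$.

Finally let $t=s$ and $\mu=(A,p)$ with $A=(v,i,f)$. Use the class
colouring. The only possible conflict is between $v_{t,\beta}$ and
$p_2^A$, when $\emptyset\ne\Delta\subseteq I(p_2)$. In that case recolour
$v_{t,\beta}$ with $4$. As $I(p_2)$ is disjoint from $I(p_1)$ and
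$I(p_3)$, a vertex $z^A$ can have the value $4$ only if $z$ is adjacent to
both $p_1$ and $p_2$ and $\Delta\subseteq I(z)$. Then $z=p$, and
\eqref{eq:del} applies.
\end{proof}

\begin{proposition}\label{prop:five}
In every $5$-colouring of $H$, the pivot of the terminals is the
coordinate $s=0$.
\end{proposition}

\begin{proof}
Suppose $\psi$ is a counterexample. Let $t$ be the least slot for which
the pivot of $K[\sgn(s-t)]$ is not $+1$; it exists since $s\le N$. This
pivot is not $-1$ either. For $t=1$ that is our assumption, and for $t>1$
it follows because $K[\sgn(s-t+1)]$ and $K[\sgn(s-t)]$ both contain
$K[\mathbf 1_{s\ge t}]$. So the pivot is $0$. Let $(\mu,\alpha)$ be the
pivot of $K[m]$, and put $\omega=(\mu,\alpha,t)$.

A coordinate of $C(t,\beta,\delta)$ consists of a function of $m$ together
with $\mathbf 1_{s=t}$. Comparing with $K[m]$ and $K[\sgn(s-t)]$, we see
that the pivot of $C(t,\beta,\delta)$ is the coordinate of $\omega$. From
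now on take $\beta=\alpha$.

If $\mu\in E(P)$, then each of the four embedded powers $K_4^{J_i}$ has
pivot $j_i(\omega)=(\mu,\emptyset)$. This contradicts
Proposition~\ref{prop:port} for $P_{t,\alpha}$.

So let $\mu=(A,p)$ with $A=(v,i,f)$; then $\omega\in W$. We claim that
$\psi(p^A)$ is a spare colour of $C=C(t,\alpha,\delta)$ for every
$\delta\in I(p)$. Take $T$ and $\sigma$ for $C$, and let $c=p^A(\omega)$.
If $\psi(p^A)\ne T$, then $\psi(p^A)=\sigma(c)$. Thus every $h\in C$ with
$h(\omega)=c$ which differs from $p^A$ everywhere outside $W$ has colour
$T$. Each $h'\in C$ with $h'(\omega)\ne c$ is adjacent to such an $h$. So
within $C$ the colour $T$ occurs only on functions with value $c$ at
$\omega$, and the roles of $T$ and $\sigma(c)$ in \eqref{eq:pivot} can be
interchanged. This proves the claim.

All these powers contain the constant functions, so by \eqref{eq:sigma}
the spare colour $\psi(p^A)$ comes with the same $\sigma$ in each of them.
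Each of $p_1^A,\dots,p_4^A$ lies in one of these powers and is adjacent to
$p^A$. By \eqref{eq:exc}, their values at $\omega$ are the images under
$\pi_{t,\omega}$ of $f_p(\ast)$, $\cl(v)$, $4$ and $f_{p_4}(\ast)$, which
are distinct. Hence $p^A,p_1^A,\dots,p_4^A$ have five different colours.
All five are adjacent to $v_{t,\alpha}$, a contradiction.
\end{proof}

\section{Double-critical graphs with a separating set of size six}
\label{sec:conn}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take two copies $H_1,H_2$ of $H$. For $a\in[2]$ and $b\in[3]$, identify
the terminal $\langle a,b\rangle$ of $H_1$ with the terminal
$\langle b,a\rangle$ of $H_2$. We view the set $U$ of these six vertices
as a grid with two rows, indexed by $a$, and three columns, indexed by
$b$. It induces the same $6$-cycle in both copies. For $i=1,2$ add a
clique $Q_i$ of $k-6$ new vertices, joined to all vertices of $H_i$. The
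resulting graph $G_k$ is connected, and $U$ separates it.

Suppose $G_k$ has a $(k-1)$-colouring. At most five colours appear on each
$H_i$, so Proposition~\ref{prop:five} applies to both. Thus there are
colours $T_1,T_2$ such that two vertices of $U$ not coloured $T_1$ have
the same colour exactly when they are in the same row, and two not
coloured $T_2$ have the same colour exactly when they are in the same
column. If $T_1\ne T_2$, then in $U$ the colour $T_2$ is confined to one
row and $T_1$ to one column. If $T_1=T_2$, this colour is confined to one
row or one column, since its class is independent. In either case some row
contains two vertices with neither colour. Their colours must be both
equal and different. Hence $\chi(G_k)\ge k$.

Let $uw$ be an edge of $H_1$. Colour $H_1-u-w$ by
Proposition~\ref{prop:four}(b) and $H_2$ by
Proposition~\ref{prop:four}(a). Both colourings give column $b$ of $U$ the
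colour $b$. Using the same $k-6$ further colours on $Q_1$ and on $Q_2$, we
obtain a $(k-2)$-colouring of $G_k-u-w$. Edges of $H_2$ are treated
symmetrically. In particular $G_6$ is double-critical and $6$-chromatic.

It remains to consider an edge meeting $Q_1$, say. Every vertex $u$ of
$H_1$ has a neighbour $w$ in $H_1-U$: a terminal has nine neighbours among
the terminals, and for $u\notin U$ we use $\delta(G_6)\ge7$~\cite{KPT}.
For an edge joining $u$ to $r\in Q_1$, take the above colouring of
$G_k-u-w$, delete $r$, and give its colour to $w$. For an edge $rr'$
inside $Q_1$, take an edge $uw$ of $H_1-U$, and in the same way pass the
colours of $r,r'$ to $u,w$.

So $G_k$ is double-critical and $k$-chromatic. It has a separating set of
size six and is therefore not complete, and it is $6$-connected
by~\cite{KPT}. By Lemma~\ref{lem:fit}, its order can be made arbitrarily
large.
\end{proof}

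\end{document}
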